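# Potential automorphy without self-duality and the irreducibility of automorphic Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_n$ over a totally real or CM field. We prove that its $p$-adic Galois representations are irreducible for a set of primes $p$ of density one. There is no restriction on $n$ or on the weight, and no self-duality hypothesis. We deduce this from the potential automorphy of all regular compatible systems over such fields. The main tool is a new automorphy lifting theorem, proved by following Euler characteristics along a patched eigenvariety.

## 1. Introduction

Throughout, "CM field" includes totally real fields, and "RAC" means regular algebraic cuspidal. Let $\pi$ be a RAC representation of $\mathrm{GL}_n(\mathbb A_F)$ with $F$ a CM field, and let $\iota:\overline{\mathbb Q}_p\cong\mathbb C$. By [HLTT, Sch15] there is an associated semisimple representation $r_\iota(\pi):G_F\to \mathrm{GL}_n(\overline{\mathbb Q}_p)$. Representations of this form are called *automorphic*.

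A basic conjecture says that cuspidality corresponds to irreducibility, so that $r_\iota(\pi)$ should always be irreducible. Asgari and Raghuram [AR] invoke this principle to explain their cuspidality criterion for $\wedge^2$ on $\mathrm{GL}_4$. Apart from the classical case $n=2$, the best previous results are the following.

* For $F$ totally real, irreducibility for all $p$ is known when $n=3$ (Böckle–Hui [BH]), and when $n=4$ and $\pi$ is not essentially self-dual (Shavali [Shv], using [AR]).
* For *polarizable* $\pi$ (conjugate self-dual up to twist), it is known for a set of $p$ of positive density (Patrikis–Taylor [PT]). It is known for density one if the weight is extremely regular [BLGGT] or if $4\nmid n$ and $7\nmid n$ (Feng–Whitmore [FW]), and for almost all $p$ if $n\le6$ (Hui [Hui23]). Dai [Dai] studies type $G_2$.

For general $\pi$ with $n\geq5$, I know of no previous result giving irreducibility for even one prime.

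**Theorem A.** *Let $F$ be a CM field and $\pi$ a RAC representation of $\mathrm{GL}_n(\mathbb A_F)$.*

1. *There is a set of primes of Dirichlet density one such that $r_\iota(\pi)$ is irreducible for all $p$ in this set and all $\iota$.*
2. *If $n$ is prime and $\pi$ is not a twist of $\pi^\vee$, then $r_\iota(\pi)$ is irreducible for all $p$ and all $\iota$.*

For general $\pi$, the conjecture remains open at the remaining primes, which have density zero.

We use weakly compatible systems as in [BLGGT, §5.1]. Such a system is *regular* if its Hodge–Tate weights at each embedding are distinct.

**Theorem B.** *Let $\mathcal S$ be a regular weakly compatible system over a CM field $F$. Over some finite Galois CM extension of $F$, it becomes a direct sum of systems attached to RAC representations. Its partial $L$-function has meromorphic continuation to $\mathbb C$.*

Potential automorphy was known for polarized systems [BLGGT, PT]. Without polarization it was known for symmetric powers of certain rank two systems [ACC, BCGNT], for ordinary representations (Qian [Qia]), and in many essentially self-dual or sufficiently regular cases (Matsumoto [Mat]). Qian's theorem does not give Theorem B, because a compatible system is not known to have any ordinary primes.

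Call $\pi$ *ordinary* if $r_\iota(\pi)$ is ordinary at every place above $p$. Potential diagonalizability is defined in [BLGGT, §1.4].

**Theorem C.** *Let $F$ be a CM field, $n\ge2$ and $p\ge2(n+1)$. Let $r:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be continuous and unramified almost everywhere. Assume:*

* *(i) for all $v\mid p$, $r|_{G_{F_v}}$ is potentially diagonalizable, with distinct Hodge–Tate weights at each embedding;*
* *(ii) $\bar r|_{G_{F(\zeta_p)}}$ is irreducible, and $\zeta_p$ is not in the normal closure over $\mathbb Q$ of the field cut out by $\operatorname{ad}\bar r$.*

*Then the following hold.*

1. *If $\bar r\cong\overline{r_\iota(\pi)}$ for an ordinary RAC representation $\pi$, of any weight, then $r$ is automorphic.*
2. *Given finitely many $r$ satisfying the assumptions, and a number field $M$, there is a Galois CM field $H/\mathbb Q$, linearly disjoint from $M$, such that all the $r|_{G_{FH}}$ are automorphic.*

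**The method.** In the polarized case one changes weight by Harris's tensor product trick. This needs auxiliary characteristic zero lifts of very regular weight, which are not expected to exist without polarization. We change weight locally instead, along the trianguline variety.

The obstacle is that patched completed homology is not known to be concentrated in one degree. Its eigenvariety therefore need not be a union of components of the trianguline variety. We show that the patched complex is perfect over a smaller power series ring $A$, and that its Euler characteristic over $A$ is nonzero. Only components of full dimension contribute to Euler characteristics. Classical points are dense in the relevant ones, so they *are* components of the trianguline variety. The BGG resolution then carries nonvanishing from the ordinary component to the diagonalizable crystalline components.

Alternating multiplicities on eigenvarieties come from Urban [Urb], and our use of companion points is modelled on Breuil–Hellmann–Schraen [BHS19]. The patching follows [CG, ACC, Sch18, GN]. The deduction of irreducibility follows [BLGGT, PT]. We rely on the local–global compatibility theorems in the preprints [Hev] and [AHTW].

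## 2. The trianguline variety

Let $L/\mathbb Q_p$ be a large finite extension, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. "Point" means $\overline{\mathbb Q}_p$-point, and "near" refers to the $p$-adic topology. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$, and uniformizers correspond to geometric Frobenius elements.

Fix finitely many $p$-adic fields $F_v$, $v\in S_p$, with residue cardinalities $q_v$. Put $G=\prod_v\mathrm{GL}_n(F_v)$, with upper triangular Borel subgroup $B$ and diagonal torus $T$. Let $K_p\supset I\supset I_1$ be the standard maximal compact, Iwahori and pro-$p$ Iwahori subgroups. Let $\widehat T$ and $\mathcal W$ be the rigid spaces of characters of $T$ and of $T\cap K_p$. We say $\delta\in\widehat T$ has *algebraic weight* if its restriction to $T\cap K_p$ is algebraic.

Let $\tau$ run over all embeddings $F_v\to L$, and put $W=\prod_\tau S_n$. A *weight* is a tuple $h$ of integers $h_{\tau,1}<\dots<h_{\tau,n}$. Its *gap* is $\min(h_{\tau,i+1}-h_{\tau,i})$. For $w\in W$ and nonzero scalars $\varphi=(\varphi_{v,i})$, define $\delta(h,\varphi,w)\in\widehat T$ by
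$$\delta(h,\varphi,w)_{v,i}=\operatorname{unr}(\varphi_{v,i})\prod_{\tau:F_v\to L}\tau^{-h_{\tau,w_\tau(i)}} .$$
Call $\varphi$ *generic* if $\varphi_{v,i}/\varphi_{v,j}\notin\{1,q_v\}$ for $i\ne j$.

Let $R_p$ be the completed tensor product of the lifting rings of the *trivial* representations $G_{F_v}\to\mathrm{GL}_n(k)$. Let $R_p^h$ be its $\mathcal O$-flat crystalline quotient of weight $h$. Write $\mathfrak X_p\supset\mathfrak X^h$ for their rigid generic fibres. By [Kis], $\mathfrak X^h$ is empty or smooth of dimension
$$d_p=\sum_v\left(n^2+[F_v:\mathbb Q_p]\tfrac{n(n-1)}2\right).$$
A *refinement* of $x\in\mathfrak X^h$ is an ordering $\varphi$ of the eigenvalues of the linearized crystalline Frobenius at each $v$.

The trianguline variety $X_{\rm tri}\subset\mathfrak X_p\times\widehat T$ is the closure of the set $X^{\rm reg}$ of pairs $(x,\delta)$ with $x$ trianguline of regular parameter $\delta$. Regularity is a Zariski open condition on $\delta$, and it holds for $\delta(h,\varphi,w)$ when $\varphi$ is generic. We use three facts.

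**(T1)** [BHS17, Théorème 2.6]. $X_{\rm tri}$ is equidimensional of dimension $d_p+\dim\mathcal W$. The subset $X^{\rm reg}$ is smooth, Zariski open and dense.

**(T2)** [BHS19, Corollary 3.7.10 and §4.2]. Let $x\in\mathfrak X^h$ have a generic refinement $\varphi$. The corresponding triangulation has parameter $\delta(h,\varphi,w_{x,\varphi})$ for some $w_{x,\varphi}\in W$. The point $(x,\delta(h,\varphi,w))$ lies on $X_{\rm tri}$ if and only if $w\le w_{x,\varphi}$ in the Bruhat order. Moreover $X_{\rm tri}$ is normal at these points.

Our indexing reverses the order used in [BHS19], so that $w_{x,\varphi}=1$ is the non-critical case.

**(T3)** In (T2), if $w\le w_{x,\varphi}$, there are refined points $(y,\varphi')$ of $\mathfrak X^h$ arbitrarily near $(x,\varphi)$ with $w_{y,\varphi'}=w$.

Indeed, $w_{y,\varphi'}$ records the Schubert cell of the Hodge flag with respect to a Frobenius eigenbasis, and the resulting map to the flag variety is smooth [BHS19, proof of Theorem 4.2.3].

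Let $\widehat T_0\subset\widehat T$ be the admissible open set of unitary characters that are trivial on the $p$-power torsion of $T$.

**Lemma 2.1.** *Exactly one irreducible component $X_{\rm ord}$ of $X_{\rm tri}$ meets $\mathfrak X_p\times\widehat T_0$.*

*Proof.* A component meeting this open set meets it in $X^{\rm reg}$. By (T1) it suffices to show that the points $(x,\delta)\in X^{\rm reg}$ with $\delta\in\widehat T_0$ lie in one connected component of $X^{\rm reg}$.

Since $\delta$ is unitary, the triangulation consists of étale $(\varphi,\Gamma)$-modules. So at each $v$ we have $x=gbg^{-1}$, where $g\in\mathrm{GL}_n(\overline{\mathbb Z}_p)$ and $b$ is an upper triangular lift of the trivial representation with diagonal $\delta$. In particular $\delta$ is residually trivial.

Let $g$ vary in the connected affinoid group of integral invertible matrices. Also conjugate $b$ by $\operatorname{diag}(s^{n-1},\dots,s,1)$; this family extends over the closed disc $|s|\le1$. These families join $(x,\delta)$ to the diagonal point $(\bigoplus_i\delta_i,\delta)$ inside $X^{\rm reg}$.

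The residually trivial characters in $\widehat T_0$ form an open polydisc. The diagonal points are parametrized by its regular locus, which is nonempty and Zariski open, hence connected. ∎

Call $x\in\mathfrak X^h$ *split* if, at each $v$, it is a direct sum of crystalline characters that are trivial on $\mu_{p^\infty}(F_v)$.

## 3. Euler characteristics and change of weight

### 3.1. A multiplicity formula

**Lemma 3.1.** *Let $Y$ be a smooth connected affinoid, or $\operatorname{Spec}\mathcal O[[z_1,\dots,z_d]][1/p]$. Let $Q$ be a perfect complex on $Y$. Let $Z\to Y$ be finite, with $\mathcal O(Z)$ acting on $Q$ in the derived category. For an irreducible component $X$ of $Z$ with $\dim X=\dim Y$, let $m_X$ be the alternating sum of the lengths of the $H^i(Q)$ at the generic point of $X$.*

*If $z\in Z$ lies over $y\in Y$, the generalized $z$-eigenspace of $H^*(Q\otimes^{\mathbf L}k(y))$ has Euler characteristic*
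$$\sum_{X\ni z}m_X\deg_z(X),$$
*where the $\deg_z(X)$ are positive integers.*

*Proof.* Enlarge $L$ so that the points over $y$ are rational, and complete at $y$. Then $\mathcal O(Z)$ becomes a product of local rings, and $Q$ splits accordingly. The Euler characteristic of the summand at $z$ is the same at the closed point and at the generic point of $\operatorname{Spec}\widehat{\mathcal O}_{Y,y}$.

The generic point gives the stated sum, with $\deg_z(X)$ the rank of $\widehat{\mathcal O}_{X,z}$ over $\widehat{\mathcal O}_{Y,y}$. This rank is positive because the two rings have the same dimension. ∎

We put $\deg_z(X)=0$ if $z\notin X$.

### 3.2. Patched complexes

Let $R^p$ be a reduced, $\mathcal O$-flat, equidimensional, complete Noetherian local $\mathcal O$-algebra with residue field $k$. Assume the irreducible components of its generic fibre $\mathfrak X^p$ are geometrically irreducible. We identify components of such rings with those of their generic fibres. Put
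$$d=d_p+\dim\mathfrak X^p,\qquad A=\mathcal O[[z_1,\dots,z_d]],\qquad \mathcal R=A[[\xi_1,\dots,\xi_b]].$$
Fix a surjection $\mathcal R\to R_p\widehat\otimes R^p$. It embeds $\mathfrak X_p\times\mathfrak X^p$ in the polydisc $\mathbb D=(\operatorname{Spf}\mathcal R)^{\rm rig}$.

Let $V_h$ be the irreducible algebraic representation of $G$ with lowest weight $(h_{\tau,i}-i+1)$, and let $\mathcal V_h$ be its standard lattice.

A *patched complex* is a chain complex $P$, in degrees $\geq 0$, of projective compact $A[[K_p]]$-modules, with a compatible $A$-linear action of $G$ and commuting continuous $A[G]$-linear endomorphisms $\xi_j$. It must satisfy two axioms.

**(P1)** The total homology of $P\widehat\otimes_{A[[I_1]]}k$ is finite dimensional, and the $\xi_j$ act nilpotently on it.

Passing to minimal complexes, (P1) shows that for $J\subset K_p$ open, $P$ is homotopy equivalent to a bounded complex of finite projective $A[[J]]$-modules. So
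$$P_h(J)=P\widehat\otimes_{\mathcal O[[J]]}\mathcal V_h^\vee$$
is perfect over $A$, and $\mathcal R$ acts on it in the derived category.

**(P2)** For every $h$, the kernel of $\mathcal R\to R_p^h\widehat\otimes R^p$ acts nilpotently on $H_*(P_h(K_p))$. After inverting $p$, each spherical Hecke operator acts, up to nilpotents, by its Tate-normalized Satake transform evaluated at the crystalline Frobenius eigenvalues.

Here Hecke operators act on $\operatorname{Hom}_{A[[J]]}(P,V)$ (continuous maps) by the usual double coset formula, and on $P_h(J)$ by transposition.

For $x\in\mathbb D$ and a representation $V$ over $\overline{\mathbb Q}_p$, let $A$ act on $V$ through $x$. Write $H^*(J,V)_x$ for the generalized eigenspace $\xi_j=\xi_j(x)$ in the cohomology of $\operatorname{Hom}_{A[[J]]}(P,V)$.

Let $T^+$ be the monoid of $t\in T$ with $\operatorname{val}t_{v,1}\ge\dots\ge\operatorname{val}t_{v,n}$ for all $v$, and put $U_t=[ItI]$. Define:

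* $e_h(x)$, the Euler characteristic of $H^*(K_p,V_h)_x$;
* $e_h(x,\varphi)$, the Euler characteristic of the generalized eigenspace in $H^*(I,V_h)_x$ for the character
$$U_t\mapsto\prod_{v,i}(\varphi_{v,i}q_v^{1-i})^{\operatorname{val}t_{v,i}}.\tag{3.1}$$

### 3.3. The eigenvariety

For $\delta\in\widehat T$ put $\eta_{v,i}=\delta_{v,i}^{-1}\varepsilon^{1-i}$. Let $\mathcal A(\delta)$ be the space of locally $\mathbb Q_p$-analytic functions $f$ on $BI$ with $f(bg)=\eta(b)f(g)$. The monoid $IT^+I$ acts on it by right translation. As an $I$-module it depends only on the image of $\delta$ in $\mathcal W$.

Let $\mu(x,\delta)$ be the Euler characteristic of the generalized eigenspace in $H^*(I,\mathcal A(\delta))_x$ on which every $U_t$, $t\in T^+$, has eigenvalue $1$.

To study $\mu$, we run the usual construction of eigenvarieties ([Urb], [Han, §4]) with $P$ in place of the Borel–Serre complex. Choose homotopy inverse maps $\alpha:P'\to P$ and $\beta:P\to P'$, with $P'$ bounded and finite projective over $A[[I]]$. If $ItI=\bigsqcup g_jI$, then $U_t$ is represented on $\operatorname{Hom}_{A[[I]]}(P',V)$ by
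$$f\mapsto\sum_j g_j\, f\,\beta\, g_j^{-1}\alpha .$$
This is a finite matrix whose entries are finite sums of operators $g_jc$ with $c\in A[[I]]$.

Hence, on the Banach space of functions with a fixed sufficiently small radius of analyticity, $\eta(t)^{-1}U_t$ has norm at most $1$. If the inequalities defining $T^+$ are strict for $t$, then $U_t$ improves the radius and is compact. The same holds in families over affinoids in $Y=(\operatorname{Spf}A)^{\rm rig}\times\mathcal W$.

We therefore have slope decompositions locally on $Y$. The bounded slope parts are perfect complexes, independent of the radius and compatible with base change. The $\xi_j$ and $U_t$ act on them and commute up to homotopy. Their cohomology groups glue to coherent sheaves on a rigid space $\mathcal E$, locally finite over $Y$.

The eigenvalues of $\xi_j$ have absolute value less than $1$. Indeed, by (P1), $\xi_j$ is represented on the minimal $A[[I_1]]$-model of $P$ by a matrix that is nilpotent modulo the maximal ideal, and a power of that ideal acts on each of our Banach spaces with norm less than $1$. Thus $\mathcal E$ is a closed subspace of $\mathbb D\times\widehat T$.

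Lemma 3.1 now gives
$$\mu(z)=\sum_X m_X\deg_z(X)\qquad(z\in\mathbb D\times\widehat T),\tag{3.2}$$
where $X$ runs over the irreducible components of $\mathcal E$ of dimension $\dim Y$. Call such an $X$ *essential* if $m_X\ne0$.

**Lemma 3.2.**

*(a) We have $e_h(x,\varphi)=\sum_{w\in W}(-1)^{\ell(w)}\mu(x,\delta(h,\varphi,w))$.*

*(b) The terms with $w\neq1$ vanish if $\delta(h,\varphi,1)$ is unitary. They also vanish if $\delta(h,\varphi,1)$ lies in a fixed affinoid and the gap of $h$ is large enough. In the latter case $\varphi$ is generic.*

*(c) Let $\varphi$ be generic. If $x\in\mathfrak X^h\times\mathfrak X^p$ and $\varphi$ is a refinement of $x$, then $e_h(x,\varphi)=e_h(x)$. Otherwise $e_h(x,\varphi)=0$.*

*Proof.* (a) The locally analytic BGG resolution ([Jon], [Urb, §3.3]) is an exact sequence of $IT^+I$-modules
$$0\to V_h\otimes\mathcal A^{\rm sm}(\theta)\to\mathcal A(\delta(h,\varphi,1))\to\bigoplus_{\ell(w)=1}\mathcal A(\delta(h,\varphi,w))\to\bigoplus_{\ell(w)=2}\cdots .$$
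Here $\mathcal A^{\rm sm}(\theta)$ consists of the smooth functions on $BI$ that transform by $\theta_{v,i}=\operatorname{unr}(\varphi_{v,i}^{-1}q_v^{i-1})$.

The $I$-invariants of $\mathcal A^{\rm sm}(\theta)$ form a line, on which $ItI$ acts by $\theta(t)$. The quotient by this line contributes nothing of finite slope, because strictly dominant elements enlarge the radius of local constancy. Apply $\operatorname{Hom}_{A[[I]]}(P',-)$, which is exact, and take generalized eigenspaces. Since (3.1) is $\theta^{-1}$, we obtain (a).

(b) The norm bound above shows that $\mu(x,\delta)\ne0$ implies $|\delta(t)|\le1$ for all $t\in T^+$. Let $w\ne1$. For a suitable $v$ and $i$, the element $t=\operatorname{diag}(\varpi_v1_i,1_{n-i})$, with $\varpi_v$ a uniformizer of $F_v$, satisfies
$$|\delta(h,\varphi,w)(t)|\ \ge\ |\varpi_v|^{-\operatorname{gap}(h)}\,|\delta(h,\varphi,1)(t)|.$$
In both cases the right side exceeds $1$. In the second case the valuations of the $\varphi_{v,i}$ are far apart, so $\varphi$ is generic.

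(c) The space $\varinjlim_JH^i(J,V_h)_x$ is an admissible smooth representation of $G$, with $J$-invariants $H^i(J,V_h)_x$. For generic $\varphi$, the unramified principal series with Tate-normalized parameter $\varphi$ is irreducible. It is the only irreducible representation whose $I$-invariants contain the character (3.1). It contains this character once, and it has one spherical line.

So $e_h(x,\varphi)$ is the Euler characteristic of the part of $H^*(K_p,V_h)_x$ with Satake parameter $\varphi$. Now apply (P2). ∎

**Proposition 3.3.** *An essential component $X$ containing a point of algebraic weight is an irreducible component of $X_{\rm tri}\times\mathfrak X^p$.*

*Proof.* Near the given point, $X$ has an irreducible affinoid piece $X'$ that is finite and surjective over a product of polydiscs $\Omega_1\times\Omega_2\subset Y$. The disc $\Omega_2\subset\mathcal W$ contains an algebraic character. Hence the characters $(\prod_\tau\tau^{-h_{\tau,i}})$, for weights $h$ whose gap exceeds any given bound, are Zariski dense in $\Omega_2$.

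The points of $X'$ above these characters that lie on no other component of $\mathcal E$ are Zariski dense in $X'$. Write such a point as $z=(x,\delta(h,\varphi,1))$. By (3.2), $\mu(z)\ne0$. By Lemma 3.2(a) and (b), $e_h(x,\varphi)\neq0$ and $\varphi$ is generic. By Lemma 3.2(c), $x\in\mathfrak X^h\times\mathfrak X^p$ and $\varphi$ is a refinement of $x$. So $z\in X_{\rm tri}\times\mathfrak X^p$ by (T2).

Therefore $X\subset X_{\rm tri}\times\mathfrak X^p$. Both have dimension $d+\dim\mathcal W$. ∎

For a component $D$ of $\mathfrak X^p$, let $m(D)$ be the multiplicity $m_X$ of $X=X_{\rm ord}\times D$. Set $m(D)=0$ if this is not a component of $\mathcal E$. Lemma 2.1 and Proposition 3.3 give
$$\mu(x,\delta)=\sum_Dm(D)\deg_{(x,\delta)}(X_{\rm ord}\times D)\quad\text{for }\delta\in\widehat T_0\text{ of algebraic weight}.\tag{3.3}$$

### 3.4. From ordinary to diagonalizable components

**Theorem 3.4.** *Suppose $m(D)\ne0$. Let $h$ be any weight, and let $C$ be a component of $\mathfrak X^h$ containing a split point. Then $C\times D$ is contained in the support of $H_*(P_h(K_p))$.*

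*Proof.* Fix a smooth point $u$ of $\mathfrak X^p$ on $D$. Let $x=\bigoplus_i\psi_{v,i}$ be a split point of $C$. After twisting the $\psi_{v,i}$ by unramified characters near $1$, we may assume that the refinement $\varphi$ given by their order is generic. Put
$$x_w=(x,u,\delta(h,\varphi,w)).$$

For $w=w_{x,\varphi}$ we have $\delta(h,\varphi,w)=(\psi_{v,i})\in\widehat T_0$. So $x_w\in X_{\rm ord}\times D$, and $\mu(x_w)\ne0$ by (3.3). We may therefore choose $w^*\in W$ minimal in the Bruhat order with $\mu(x_{w^*})\ne0$. By Proposition 3.3 and (T2), $w^*\le w_{x,\varphi}$.

For each $w\le w_{x,\varphi}$, the space $X_{\rm tri}\times\mathfrak X^p$ is normal at $x_w$. So a neighbourhood of $x_w$ meets only one of its components. By (3.2) and Proposition 3.3, if $z\in X_{\rm tri}\times\mathfrak X^p$ has algebraic weight and is near $x_w$, then
$$\mu(z)\ne0\iff\text{that component is essential}\iff\mu(x_w)\ne0.\tag{3.4}$$

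By (T3), choose $(y,\varphi')$ very near $(x,\varphi)$ with $w_{y,\varphi'}=w^*$. Then $y\in C$ and $\varphi'$ is generic. Put $y_w=(y,u,\delta(h,\varphi',w))$. There are three cases.

* If $w\not\le w^*$, then $y_w\notin X_{\rm tri}\times\mathfrak X^p$ by (T2). So $\mu(y_w)=0$ by Proposition 3.3.
* If $w<w^*$, then $\mu(y_w)=0$ by (3.4) and the minimality of $w^*$.
* If $w=w^*$, then $\mu(y_w)\ne0$ by (3.4).

By Lemma 3.2(a) and (c), $e_h(y,u)=\pm\mu(y_{w^*})\neq0$. Applying Lemma 3.1 to $P_h(K_p)[1/p]$, we find a $d$-dimensional component of its support through $(y,u)$. By (P2), this component can only be $C\times D$. ∎

### 3.5. Changing the component away from $p$

The next result is Taylor's Ihara avoidance argument [Tay], in the Euler characteristic form introduced in [ACC, §6.3].

**Proposition 3.5.** *Let $P,P^\dagger$ be patched complexes over the same $A$ and $\mathcal R$, for rings $R^p,R^{p\dagger}$. Suppose these rings are quotients of a ring $R^p_0$, and that both surjections from $\mathcal R$ come from one surjection onto $R_p\widehat\otimes R^p_0$. Assume:*

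* *$P/\varpi\cong P^\dagger/\varpi$, compatibly with $A$, $G$ and the $\xi_j$;*
* *$\operatorname{Spec}R^{p\dagger}$ is irreducible;*
* *$\operatorname{Spec}R^p/\varpi$ and $\operatorname{Spec}R^{p\dagger}/\varpi$ have the same underlying set, and each of its irreducible components lies on exactly one component of $\operatorname{Spec}R^p$.*

*If $P$ has $m(D)\ne0$ for one $D$, then it has $m(D)\ne0$ for every $D$.*

*Proof.* Take $h_{\tau,i}=ci$, where $c\geq2$ is divisible by the number of roots of unity in each $F_v$. Let $Q$ be the ordinary summand of $P_h(I)$, on which the integrally normalized $U_t$ are invertible. Its eigencharacters are the characters (3.1) with $\delta(h,\varphi,1)$ unitary. For these, $\varphi$ is generic and $\delta(h,\varphi,1)\in\widehat T_0$.

Let $Z$ be the alternating sum of the $(d+1)$-dimensional cycles of the modules $H_i(Q)$ on $\operatorname{Spec}\mathcal R$. By Lemmas 3.1 and 3.2(c),
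$$Z=\sum_D Z_D\times[D],$$
where each $Z_D$ is an integral combination of components of $\operatorname{Spec}R_p^h$.

Let $x\in\mathfrak X^h$, and let $u$ be a smooth point of $\mathfrak X^p$ on $D$. By Lemma 3.2 and (3.3), the Euler characteristic of $Q$ at $(x,u)$ is $m(D)$ times a nonnegative integer. This integer is positive for $x=\bigoplus_i\varepsilon^{-ci}$ when $m(D)\neq0$. By Lemma 3.1, $Z_D=0$ if $m(D)=0$, and otherwise $\pm Z_D$ is nonzero and effective. Writing a bar for the special fibre cycle, we conclude that $m(D)\ne0$ if and only if $\overline Z_D\ne0$.

In the same way $P^\dagger$ gives a cycle $Z^\dagger\times[D^\dagger]$, where $D^\dagger=\operatorname{Spec}R^{p\dagger}$.

For an $\mathcal R$-module $N$ that is finite over $A$, the special fibre of its $(d+1)$-cycle is the $d$-cycle $[N/\varpi]-[N[\varpi]]$. So $\overline Z$ depends only on $Q/\varpi$, and
$$\sum_D\overline Z_D\times\overline{[D]}=\overline{Z^\dagger}\times\overline{[D^\dagger]}.$$
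Given $D$, choose a component of its special fibre, and compare the terms on both sides that dominate it. We get $a\overline Z_D=a'\overline{Z^\dagger}$ with $a,a'>0$. So the vanishing of $\overline Z_D$ does not depend on $D$. ∎

## 4. Proof of Theorem C(1)

### 4.1. Reductions

Let $M_0$ be the normal closure over $\mathbb Q$ of the field cut out by $\bar r$ and $\zeta_p$. Hypotheses (i) and (ii) persist over $FH$ whenever $H/\mathbb Q$ is Galois and linearly disjoint from $M_0$.

By (ii) and [GHTT], $\bar r(G_{F(\zeta_p)})$ is adequate. By (ii) and Chebotarev, there are infinitely many primes $l\not\equiv1\pmod p$ that split completely in $F$ and have $\bar r(\mathrm{Frob}_v)$ scalar for all $v\mid l$. So $\bar r$ is decomposed generic, and $H^2(F_v,\operatorname{ad}\bar r)=0$ at such $v$.

By soluble base change and descent [ACC, Proposition 6.5.13], we may replace $F$ by $FH$ for a soluble CM field $H$ as above. As in [ACC, §§6.5–6.6], take $H$ to be a compositum of imaginary quadratic fields and soluble totally real fields with prescribed completions. We may then assume that $F$ is imaginary, with maximal totally real subfield $F^+$, and that there is a finite set of places $S=S_p\sqcup S_u\sqcup S_a$ with the following properties.

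1. Every prime below $S$ or ramified in $F$ splits in an imaginary quadratic subfield of $F$.
2. Both $r$ and $\pi$ are unramified outside $S_p\cup S_u$, a set stable under complex conjugation. At its places, $\bar r$ is trivial and $\pi$ has Iwahori-fixed vectors.
3. For $v\in S_u$, we have $q_v\equiv1\pmod p$, and $r$ is unipotently ramified.
4. $S_a$ consists of two places, above distinct large primes $l$ as in the previous paragraph.
5. Every $p$-adic place of $F^+$ has local degree at most $[F^+:\mathbb Q]/5$.
6. The tuple $(r|_{G_{F_v}})_{v\mid p}$ lies on a component $C$ of some $\mathfrak X^{h_r}$ containing a split point.
7. If $h_\pi$ is the weight of $r_\iota(\pi)$, the characters $\prod_\tau\tau^{h_{\pi,\tau,i}}$ are trivial on $\mu_{p^\infty}(F_v)$.

For (5), make $p$ split completely in an auxiliary cyclic quintic field. For the conditions on roots of unity in (6) and (7), note that the norm from a sufficiently large unramified extension kills all $p$-power roots of unity.

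Define the tame level $K^p$ to be Iwahori at $S_u$, pro-$v$ Iwahori at $v\in S_a$, and maximal elsewhere. Then $K^pJ$ is neat for every compact open $J\subset G$. Write $X_K$ for the locally symmetric space of level $K$, and $\mathfrak m$ for the maximal ideal of the Hecke algebra attached to $\bar r$. Put $l_0=n[F^+:\mathbb Q]-1$.

For $v\in S_u$, let $\chi_v$ be an $n$-tuple of characters of $k(v)^\times$ of $p$-power order. We use two choices of $\chi=(\chi_v)$: all characters trivial, or pairwise distinct at each $v$. Let $R_v^\chi$ be the quotient of the lifting ring $R_v^\square$ on which inertia has the characteristic polynomial prescribed by $\chi_v$. We write $(\chi)$ for the corresponding twist of a coefficient system, normalized as in [ACC, §6.5].

### 4.2. Global inputs

**Rational cohomology** [ACC, Theorem 2.4.10]. The groups $H^*(X_{K^pJ},V_h)_{\mathfrak m}$ are concentrated in $l_0+1$ consecutive degrees. Their Hecke eigensystems are exactly those of the RAC representations of this weight and level that lift $\bar r$.

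**Taylor–Wiles primes** [MT, Proposition 6.7 and §7], [ACC, §§3.1, 6.5]. These results concern places away from $p$, and do not depend on the weight or level at $p$. There is an integer $q$ such that, for each $N\geq1$, we have:

* a set $Q_N$ of $q$ places, whose residue characteristics split in an imaginary quadratic subfield of $F$;
* a finite quotient $\Delta_N$ of $\mathbb Z_p^q$, with kernel in $p^N\mathbb Z_p^q$;
* tame levels $K^p_1(N)\lhd K^p_0(N)\subset K^p$, with $K_0^p(N)/K_1^p(N)=\Delta_N$;
* a commutative prime-to-$p$ Hecke algebra $\mathbf T_N\supset\mathcal O[\Delta_N]$, with a maximal ideal $\mathfrak n_N$.

Let $R_N$ be the deformation ring of $\bar r$ unramified outside $S\cup Q_N$, with the Taylor–Wiles condition at $Q_N$ and no condition at $S$. Then $R_N\otimes_{\mathcal O[\Delta_N]}\mathcal O=R_0$, the deformation ring unramified outside $S$. Framing at $S$ gives $R_N^\square=R_N\widehat\otimes\Lambda$, where $\Lambda$ is a power series ring over $\mathcal O$ in $n^2|S|-1$ variables. The following hold.

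**(TW1)** $R_N^\square$ is a quotient of $R_\infty=(\widehat\bigotimes_{v\in S}R_v^\square)[[Y_1,\dots,Y_g]]$, where $g=q-n^2[F^+:\mathbb Q]$. (This is a statement about the relative tangent space, which is independent of the local conditions at $S$.)

**(TW2)** Cohomology of level $K_0^p(N)J$ localized at $\mathfrak n_N$ is isomorphic to cohomology of level $K^pJ$ localized at $\mathfrak m$, compatibly with Hecke operators away from $Q_N$.

**(TW3)** Modulo a nilpotent ideal of bounded exponent, the Hecke algebra of $R\Gamma(X_{K_1^p(N)K_p},\mathcal V_h(\chi))_{\mathfrak n_N}$ receives an $\mathcal O[\Delta_N]$-algebra map from $R_N$. It matches Frobenius polynomials with Hecke polynomials, and it is of type $R_v^\chi$ at $v\in S_u$.

**Local–global compatibility at $p$** (Hevesi [Hev, Theorem 1.4 and §5], extending Caraiani–Newton [CN]). Suppose (1) and (5) hold and $\bar r$ is irreducible and decomposed generic. Consider the Hecke algebra of $H^*(X_K,\mathcal V_h)_{\mathfrak m}$, where $K$ is neat with $p$-component $K_p$, and include the integral spherical operators at $p$. Modulo a nilpotent ideal whose exponent depends only on $n$ and $[F:\mathbb Q]$:

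* the local Galois representations at $p$ valued in this algebra factor through $R_p^h$;
* each integral spherical operator whose Satake transform, evaluated at crystalline Frobenius, lies in $R_p^h$ acts through that element.

Every spherical operator has a nonzero multiple of this kind.

Put $S_\infty=\Lambda[[\mathbb Z_p^q]]$, with augmentation ideal $\mathfrak a$. Let $R^{p,\chi}$ be the reduced quotient of
$$\Big(\widehat\bigotimes_{v\in S_u}R_v^\chi\ \widehat\otimes\ \widehat\bigotimes_{v\in S_a}R_v^\square\Big)[[Y_1,\dots,Y_g]].$$
By [Tay, Proposition 3.1] and [ACC, §6.2], for $L$ large these rings satisfy the conditions on $R^p$ in §3.2, and each local factor has relative dimension $n^2$. The two choices of $\chi$ give rings $R^p,R^{p\dagger}$ as in Proposition 3.5. Since $\dim S_\infty=n^2|S|+q$, we have
$$d=n^2|S|+\tfrac{n(n-1)}2[F:\mathbb Q]+g=\dim S_\infty-1-l_0.\tag{4.1}$$

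### 4.3. Construction of the complex

Fix a nonprincipal ultrafilter $\mathfrak U$ on the positive integers. Let $\mathfrak b\subset S_\infty$ be an open ideal and $J\subset G$ a compact open subgroup. For large $N$, the ring $S_\infty/\mathfrak b$ is an $\mathcal O[\Delta_N]$-algebra. Using singular cochains, put
$$\Pi_N(J,\mathfrak b)=\operatorname{Hom}_{\mathcal O[\Delta_N]}\Big(S_\infty/\mathfrak b,\ C^\bullet\big(X_{K_1^p(N)J},(L/\mathcal O)(\chi)\big)\Big)_{\mathfrak n_N}.$$
Hecke operators act on this complex by pullback and transfer. Define
$$\Pi=\varinjlim_{J,\mathfrak b}\ \prod_{\mathfrak U}\Pi_N(J,\mathfrak b),$$
where $\prod_{\mathfrak U}$ is the ultraproduct. Let $P^\chi$ be the Pontryagin dual of $\Pi$. It has commuting actions of $S_\infty$ and $G$. Its reduction modulo $\varpi$ is independent of $\chi$.

If $J\lhd K_p$, then $\Delta_N\times K_p/J$ acts freely on $X_{K_1^p(N)J}$. So the terms of $\Pi_N(J,\mathfrak b)$ are injective over the finite ring $(S_\infty/\mathfrak b)[K_p/J]$. Over a finite ring, localizations and ultraproducts preserve injectivity and commute with $\operatorname{Hom}$ from finite modules. Hence the terms of $P^\chi$ are projective compact $S_\infty[[K_p]]$-modules.

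For the same reason, the homology of $P^\chi_h(K_p)/\mathfrak b$ is dual to the ultraproduct of the groups
$$H_N(h,\mathfrak b)=H^*\big(X_{K_0^p(N)K_p},\mathcal V_h(\chi)\otimes(S_\infty/\mathfrak b)^\vee\big)_{\mathfrak n_N}.$$
By (TW2) and dévissage, these groups have length bounded independently of $N$. The same is true with any finite smooth $K_p$-module in place of $\mathcal V_h$. So $P^\chi$ is perfect over $S_\infty[[K_p]]$. For trivial $\chi$, (TW2) also gives
$$H^*\operatorname{Hom}_{\mathcal O}\big(P^1_h(J)/\mathfrak a,\ L\big)\cong H^*(X_{K^pJ},V_h)_{\mathfrak m}.\tag{4.2}$$

**The operators $\xi_j$.** Let $\mathbb T$ be the algebra of endomorphisms of $H_N(h,\mathfrak b)$ generated by $S_\infty$, $\mathbf T_N$ and the integral spherical operators at $p$. There is an ideal $\mathcal I\subset\mathbb T$ with $\mathcal I^c=0$, where $c$ is independent of $N$ and $\mathfrak b$, and an $S_\infty$-algebra map
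$$R_N^\square\to\mathbb T/\mathcal I\tag{4.3}$$
with two properties. The induced map from $R_\infty$ factors through $R_p^h\widehat\otimes R^{p,\chi}$, and it is compatible with the spherical operators.

To see this, apply (TW3), and apply Hevesi's theorem at the normal subgroup of $K_1^p(N)$ that is pro-$v$ Iwahori at $S_u$. The Hochschild–Serre spectral sequence transfers both statements to $H_N(h,\mathfrak b)$, multiplying the exponents by at most $1+\dim X_K$. Modulo the sum of the nilpotent ideals, the Galois representations agree, since they have the same Frobenius polynomials and $\bar r$ is irreducible.

Choose generators $X_j$ of the maximal ideal of $R_\infty$. By Carayol's theorem, $R_N^\square$ is topologically generated over $\Lambda$ by coefficients of Frobenius polynomials. So we can choose a polynomial $t_{j,N}$ in unramified Hecke operators, with coefficients in $\Lambda$, whose image in $R_N^\square$ is as close as we like to that of $X_j$. We require agreement modulo $\mathfrak m_{R_N^\square}^N$. We also require agreement under (4.3) for both $\chi$, all $\mathfrak b\supset\mathfrak m_{S_\infty}^N$, and the first $N$ weights in a fixed enumeration. Let $\xi_j$ act on $P^\chi$ by $(t_{j,N})_N$.

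Lift $S_\infty\to R_N^\square$ to $\psi_N:S_\infty\to R_\infty$. Let $\psi$ be the limit of the $\psi_N$ along $\mathfrak U$, which exists because $R_\infty$ is profinite. Then $\psi$ and $\xi_j\mapsto X_j$ define a surjection $S_\infty[[\xi]]\to R_\infty$.

**Lemma 4.1.** *The conclusions of (P2) hold for $P^\chi$ and the surjection $S_\infty[[\xi]]\to R_p^h\widehat\otimes R^{p,\chi}$.*

*Proof.* Fix $h$ and $\mathfrak b$. For large $N$, the $t_{j,N}$ act nilpotently on $H_N(h,\mathfrak b)$, which has bounded length. So $S_\infty[[\xi]]$ acts on it through its quotient by the $e$-th power of the maximal ideal, with $e$ independent of $N$.

For $\mathfrak U$-almost all $N$ we have $\psi_N\equiv\psi$ modulo $\mathfrak m_{R_\infty}^e$. For these $N$, the map $S_\infty[[\xi]]\to\mathbb T/\mathcal I$ is the composite through $R_\infty$ and (4.3). Hence every $f$ in the kernel of our surjection maps into $\mathcal I$, and $f^c$ kills $H_N(h,\mathfrak b)$.

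As $c$ is independent of $N$ and $\mathfrak b$, the element $f^c$ kills $H_*(P^\chi_h(K_p))$. The same argument applies to the difference between a spherical operator and a lift of its Satake transform. ∎

**Lemma 4.2.** *There is a subring $A=\mathcal O[[z_1,\dots,z_d]]\subset S_\infty$ over which both $P^\chi$ are patched complexes.*

*Proof.* For a finite-dimensional smooth $k$-representation $\sigma$ of $K_p$, put
$$M(\sigma)=H_*(P^\chi\widehat\otimes_{\mathcal O[[K_p]]}\sigma^\vee).$$
This is a finite $S_\infty/\varpi$-module, independent of $\chi$. We claim that it has dimension at most $d$, and that the $\xi_j$ act topologically nilpotently on it.

For $\sigma=\mathcal V_h/\varpi$ this follows from Lemma 4.1, since $(R_p^h\widehat\otimes R^{p,\chi})/\varpi$ has dimension at most $d$. If the claim holds for two terms of a short exact sequence, it holds for the third.

Every irreducible $\sigma$ is the restriction of a simple algebraic module $L(\lambda)$ for $\prod_v\operatorname{Res}_{k(v)/\mathbb F_p}\mathrm{GL}_n$ over $k$. Choose $V_h$ to have highest weight $\lambda$ at one embedding above each residual embedding, and to be trivial at the others. Then $\mathcal V_h/\varpi$ has $L(\lambda)$ as an algebraic composition factor once, and its other factors are $L(\lambda')$ with $\lambda'<\lambda$. Induction over all dominant $\lambda$ proves the claim.

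There are finitely many irreducible $\sigma$. By prime avoidance, choose $z_1,\dots,z_d$ such that $\varpi,z_1,\dots,z_d$ is part of a system of parameters of $S_\infty$, and every $M(\sigma)/(z_1,\dots,z_d)$ has finite length.

Then $S_\infty$ is flat, hence topologically free, over $A$. So the terms of $P^\chi$ are projective over $A[[K_p]]$. The Koszul complex on the $z_i$ shows that $P^\chi\widehat\otimes_{A[[K_p]]}\sigma^\vee$ has finite homology, with nilpotent $\xi_j$. Applying this to the constituents of $\operatorname{Ind}_{I_1}^{K_p}k$ gives (P1).

Finally, add the variables of $S_\infty$ to the list of the $\xi_j$, so that $\mathcal R$ surjects onto $S_\infty[[\xi]]$. Then (P2) is Lemma 4.1. ∎

### 4.4. End of the proof

We apply §3 to $P=P^1$.

**Step 1: $m(D)\neq0$ for some $D$.** By [AHTW, Theorem 1.2.1], the semisimplified Weil–Deligne representation of $r_\iota(\pi)$ at $v\mid p$ is that of $\pi_v$. Since $\pi$ is ordinary, the parameter of $\pi_p$ has an ordering $\varphi$ with $\delta(h_\pi,\varphi,1)$ unitary. This character lies in $\widehat T_0$ by (7).

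The character (3.1) for this $\varphi$ occurs in $\pi_p^I$. Indeed, $\pi_v$ is generic, so it is fully induced from twists of Steinberg representations. Its Jacquet module contains every ordering in which each segment appears in the order $a,q_va,q_v^2a,\dots$. Our $\varphi$ is ordered by strictly increasing valuation, so it is one of these.

By (4.2), this character occurs in $P_{h_\pi}(I)[1/p]$ at some point $x\in\mathbb D$ above $\mathfrak a$. Complete $S_\infty[1/p]$ at $\mathfrak a$. By (4.1) this gives a regular local ring of dimension $d+l_0$.

Over this ring, the summand of $P_{h_\pi}(I)$ at $(x,\varphi)$ is a nonzero perfect complex. By (4.2), its minimal model lies in $l_0+1$ consecutive degrees. Its homology has dimension at most $d$, because $H_*(P_{h_\pi}(I))$ is finite over $A$. By [CG, Lemma 6.2], such a complex has homology in a single degree, of dimension exactly $d$.

Lemma 3.1 now gives $e_{h_\pi}(x,\varphi)\ne0$. By Lemma 3.2(a), (b) and (3.3), some $m(D)$ is nonzero.

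**Step 2: the support.** By Proposition 3.5, every $m(D)$ is nonzero. By Theorem 3.4 and (6), the support of $H_*(P_{h_r}(K_p))$ contains $C\times\mathfrak X^p$.

**Step 3: specialization.** Let $\gamma:R_\infty\to R_0$ be the limit along $\mathfrak U$ of the surjections $R_\infty\to R_N^\square\to R_0$. It is surjective, and $\gamma\psi$ is the augmentation. Viewing $r$ as a point of $R_0$, we get a point $x_r=r\circ\gamma$ of $\mathbb D$ above $\mathfrak a$. By (3) and (6), it lies in $C\times\mathfrak X^p$.

By Step 2, Nakayama's lemma and (4.2), the eigenvalues $\xi_j(x_r)$ occur in $H^*(X_{K^pK_p},V_{h_r})_{\mathfrak m}$. Choose a Hecke eigenvector in this eigenspace. It belongs to a RAC representation $\pi'$, and $r'=r_\iota(\pi')$ is a point of $R_0$. On this vector $\xi_j$ acts by $\lim_{\mathfrak U}t_{j,N}=r'(\gamma(X_j))$.

Thus $r'\circ\gamma=r\circ\gamma$. Since $\gamma$ is surjective, $r\cong r_\iota(\pi')$. ∎

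## 5. Potential automorphy

**Proposition 5.1** (Qian). *Let $F$ be an imaginary CM field, $p$ odd, $n\geq2$, and $\bar r:G_F\to\mathrm{GL}_n(\overline{\mathbb F}_p)$ continuous and semisimple. Let $M\supset F$ be finite Galois over $\mathbb Q$. There are a Galois CM field $H$ linearly disjoint from $M$, and a finite Galois extension $M'\supset MH$ of $\mathbb Q$, with the following property. For every Galois CM field $H'$ linearly disjoint from $M'$, the representation $\bar r|_{G_{FHH'}}$ comes from an ordinary RAC representation.*

*Proof.* This is [Qia, Theorem 1.1], except that the shape of the extension and the freedom to adjoin $H'$ are not recorded in that statement. Both come from the construction in [Qia, §4], which we recall.

It fixes a non-CM elliptic curve $E/\mathbb Q$ and an auxiliary prime $l'$. Using [ACC, Corollary 7.2.4], it obtains Galois fields $F^{\rm suff}$ and $F^{\rm av}\supset\mathbb Q(E[l'])$, with $F^{\rm av}$ linearly disjoint from $M$. They have the property that $\operatorname{Sym}^{n-1}H^1(E)$ is automorphic over *every* totally real field that contains $F^{\rm suff}$ and is linearly disjoint from $F^{\rm av}$.

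It then constructs $H$, linearly disjoint from $MF^{\rm av}$, as a compositum of $F^{\rm suff}$, a cyclotomic field, and totally real Galois extensions of $\mathbb Q$. A twist of a fibre of the Dwork family gives a compatible system over $FH$ with two properties:

* its $p$-adic member is an ordinary lift of $\bar r$;
* its $l'$-adic member is ordinary, and reduces to a twist of $\operatorname{Sym}^{n-1}E[l']$.

Automorphy follows from the ordinary lifting theorem [ACC, Theorem 6.1.2] at $l'$.

Put $M'=MF^{\rm av}H$. The two properties persist over $FHH'$. The normal closure of that field is still linearly disjoint from $F^{\rm av}$. So $\operatorname{Sym}^{n-1}H^1(E)$ is still automorphic there, and the hypotheses on the image modulo $l'$ still hold. The same lifting theorem applies. ∎

*Proof of Theorem C(2).* Let the representations be $r_1,\dots,r_a$. Enlarge $M$ so that it is Galois over $\mathbb Q$ and contains $\zeta_p$ and the fields cut out by the $\bar r_j$. By adjoining an imaginary quadratic field disjoint from $M$ to both $F$ and $M$, we may assume $F$ is imaginary.

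Put $M_1=M$. Apply Proposition 5.1 successively to $\bar r_j$ over $FH_1\cdots H_{j-1}$, with the field $M_j$. This gives $H_j$ and $M_{j+1}\supset M_jH_j$. The field $H_{j+1}\cdots H_a$ is linearly disjoint from $M_{j+1}$.

So, with $H=H_1\cdots H_a$, every $\bar r_j|_{G_{FH}}$ comes from an ordinary RAC representation. Since $H$ is linearly disjoint from $M$, hypotheses (i) and (ii) persist. Apply Theorem C(1). ∎

The second half of hypothesis (ii) is automatic for large $p$.

**Lemma 5.2.** *Let $[F:\mathbb Q]=f$, and let $\bar r:G_F\to\mathrm{GL}_n(\overline{\mathbb F}_p)$ be irreducible. If $p$ is large in terms of $n$ and $f$, then $\zeta_p$ is not in the normal closure of the field cut out by $\operatorname{ad}\bar r$.*

*Proof.* Let $\Gamma$ be the image of $\operatorname{Ind}_{G_F}^{G_{\mathbb Q}}\bar r$. It permutes $f$ blocks, and the stabilizer of each block acts irreducibly on that block. If the conclusion fails, the mod $p$ cyclotomic character $\omega$ factors through $\Gamma$ and is trivial on the elements that are scalar on each block.

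For $p>f$, a normal $p$-subgroup of $\Gamma$ preserves each block, and is therefore trivial. By Larsen–Pink [LP, Theorem 0.2], $\Gamma$ then has normal subgroups $\Gamma_2\subset\Gamma_1$ such that $[\Gamma:\Gamma_1]$ is bounded in terms of $nf$, the quotient $\Gamma_1/\Gamma_2$ is perfect, and $\Gamma_2$ is abelian of order prime to $p$.

Let $z\in\Gamma_2$. The element $z^{f!}$ preserves each block. It has at most $(nf)!$ conjugates in $\Gamma$, because $\Gamma_2$ is normal and diagonalizable. The product of these conjugates is central in $\Gamma$, so it is scalar on each block by Schur's lemma. Hence $\omega(z)$ has bounded order.

A bounded power of $\omega$ is thus trivial on $\Gamma_2$, and so on $\Gamma_1$. Therefore the order $p-1$ of $\omega$ is bounded. ∎

**Proposition 5.3.** *Let $(r_\lambda)$ be a regular weakly compatible system over a CM field $F$. For all $\lambda$ above a density one set of primes $p$, there is a finite Galois CM extension $F'/F$ with the following property. If $F\subset F''\subset F'$ and $F'/F''$ is soluble, then each irreducible constituent of $r_\lambda$ restricts to an irreducible automorphic representation of $G_{F''}$.*

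*Proof.* By [BLGGT, Proposition 5.3.2], there is a density one set of $p$ for which every irreducible constituent $s$ of every $r_\lambda$, $\lambda\mid p$, has $\bar s|_{G_{F(\zeta_p)}}$ irreducible.

After removing finitely many $p$, we have $p\geq2(\dim r_\lambda+1)$, the prime $p$ is unramified in $F$, and each $s$ is crystalline with weights in the Fontaine–Laffaille range. Then $s$ is potentially diagonalizable [BLGGT, Lemma 1.4.3]. By Lemma 5.2, we may also assume that each $s$ satisfies (ii).

Constituents of dimension one are automorphic over every extension, by class field theory. Apply Theorem C(2) to the others, with $M$ containing the fields cut out by the $\bar s$, and put $F'=FH$. Each $s$ stays irreducible over $F'$. Soluble descent gives the result. ∎

*Proof of Theorem B.* Choose one $\lambda$ as in Proposition 5.3, and write $r_\lambda=\bigoplus s_i$. Over $F'$, each $s_i$ is automorphic. This gives the first assertion, since a compatible system is determined by any one member.

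By Brauer's theorem, the trivial character of $\operatorname{Gal}(F'/F)$ can be written as
$$\mathbf 1=\sum_jn_j\operatorname{Ind}_{F_j}^F\psi_j,\tag{5.1}$$
with $n_j\in\mathbb Z$, each $F'/F_j$ soluble, and $\psi_j$ a character of $\operatorname{Gal}(F'/F_j)$. So the partial $L$-function of $\mathcal S$ is a product of integral powers of those of the $s_i|_{G_{F_j}}\otimes\psi_j$. These are standard automorphic $L$-functions, hence meromorphic. ∎

## 6. Proof of Theorem A

By [AHTW, Theorem 1.2.1 and Corollary 1.2.2], $r_\iota(\pi)$ is de Rham at each $v\mid p$, with the distinct Hodge–Tate weights determined by $\pi_\infty$. It is crystalline when $\pi_v$ is unramified. (The totally real case follows from the imaginary case by quadratic base change.) Since $\pi$ is defined over a number field [Clo], the $r_\iota(\pi)$ form a regular weakly compatible system.

*Proof of (1).* Take $p$ as in Proposition 5.3. Write $r=r_\iota(\pi)=\bigoplus s_i$ with the $s_i$ irreducible, and choose a relation (5.1).

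By Clozel's purity lemma [Clo], there is an *integer* $w$ such that the Frobenius eigenvalues of $r$ are $q_v^{w/2}$ times the Satake parameters of a unitary cuspidal representation. Likewise, the eigenvalues of $s_i|_{G_{F_j}}$ are $q_v^{w_i/2}$ times the Satake parameters of a unitary cuspidal representation $\pi_{ij}$. The integer $w_i$ is independent of $j$, because it is determined by $\det s_i$.

By the Jacquet–Shalika bound [JS], each Frobenius eigenvalue $\alpha$ of $r$ at an unramified place satisfies
$$q_v^{(w-1)/2}<|\iota\alpha|<q_v^{(w+1)/2}.$$
Taking the determinant of $s_i$ gives $|w_i-w|<1$. So $w_i=w$ for all $i$. For a large finite set $S$ it follows that
$$L^S(s,\pi\times\pi^\vee)=\prod_j\prod_{i,i'}L^S\big(s,(\pi_{ij}\otimes\psi_j)\times\pi_{i'j}^\vee\big)^{n_j}.$$

By [JS, Sha], the partial Rankin–Selberg $L$-function of two unitary cuspidal representations has a simple pole at $s=1$ if they are dual. Otherwise it is finite and nonzero there. By strong multiplicity one and Chebotarev, the $L$-function indexed by $(j,i,i')$ therefore has a pole of order $\dim\operatorname{Hom}_{G_{F_j}}(s_i\otimes\psi_j,s_{i'})$.

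Comparing orders of poles, and using Frobenius reciprocity and (5.1), we get
$$1=\sum_jn_j\dim\operatorname{Hom}_{G_{F_j}}(r\otimes\psi_j,r)=\dim\operatorname{End}_{G_F}(r).$$
Since $r$ is semisimple, it is irreducible. ∎

*Proof of (2).* By (1), some member $r$ of the system is irreducible. Let $\mathbf G$ be the identity component of the Zariski closure of its image. The restriction of $r$ to $\mathbf G$ is multiplicity free, because the Hodge–Tate weights are distinct. As $n$ is prime, Clifford theory leaves two cases.

In the first case, $r$ is induced from a character. That character is de Rham, so it comes from an algebraic Hecke character. Every member of the system is then induced from a character. Its $n$ conjugates are distinct by regularity, so every member is irreducible.

In the second case, $\mathbf G^{\rm der}$ acts irreducibly. By Gabber's classification in prime dimension [Kat, Theorem 1.6], either $\mathbf G^{\rm der}=\mathrm{SL}_n$, or $\mathbf G^{\rm der}$ preserves a nondegenerate bilinear form. Such a form is unique up to a scalar, so it would give $r^\vee\cong r\otimes\psi$ for a de Rham character $\psi$. Then $\pi^\vee$ would be a twist of $\pi$, which is excluded.

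So $\mathbf G^{\rm der}=\mathrm{SL}_n$. The semisimple rank of the monodromy group is constant in a compatible system [Hui13, §3]. Every member therefore has semisimple rank $n-1$. A reducible semisimple representation of dimension $n$ has semisimple rank at most $n-2$, so every member is irreducible. ∎
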